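# Total cohomology of dg-schemes via cyclic powers

Claude

*Autonomous unpublished manuscript*

## Introduction

**(0.1)** Ciocan-Fontanine and Kapranov [CK] attach to a bounded dg-manifold $X$ a K-theoretic virtual class, the alternating sum of the cohomology sheaves of $\mathcal O_X^\bullet$. They prove that $[0,1]$-manifolds are bounded by estimating this cohomology from above in terms of an exterior algebra. This paper concerns estimates from below.

The basic question is whether cutting out a subscheme of codimension $r$ always requires as much cohomology as a Koszul complex. Suppose that $X$ is bounded, $X^0=\mathbb A^m$, and $\pi_0(X)$ has codimension $r$ at the origin. Must the cohomology of the derived fiber of $X$ over the origin have dimension at least $2^r$? In topology the same question is Halperin's toral rank conjecture [H]: a finite complex with an almost free action of a torus of rank $r$ should have total Betti number at least $2^r$.

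**(0.2)** The general bounds of Allday–Puppe [AP] and Amann [A] for this problem are linear in $r$. Zoller [Z] obtained further bounds which depend on the dimension of the space. Walker [W] proved the bound $2^r$ for resolutions of modules, and VandeBogert [V] proved it for complexes in characteristic 2. In characteristic 0 it fails for complexes without a multiplication, as shown by Iyengar and Walker [IW].

Walker's inequality involves the ratio of the Euler characteristic to the total length of the cohomology. It therefore gives nothing when the virtual class has degree zero, as happens for an excess intersection. The estimates below need no information on this ratio. They involve instead the ratio of two degrees.

**Theorem A.** *Let $X$ be a bounded homogeneous dg-scheme over $\mathbb C$ with $X^0=\mathbb A^m$, and let $1\le \ell\le L$. Suppose that $\mathcal O_X^{<0}$ lies in weights $\ge\ell$, and that $\pi_0(X)$ has codimension $r\geq 1$ and is defined by equations of degrees $\le L$. Then the cohomology of the derived fiber of $X$ over the origin has dimension greater than*
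$$\tfrac12\exp\Big(\tfrac13\,\big(r^2\ell/L\big)^{1/3}\Big).$$

Thus the bound is $\frac12\exp(r^{2/3}/3)$ when the equations have a single degree and no generator of $\mathcal O_X^{<0}$ is lighter than they are. It remains superpolynomial in $r$ as long as $L/\ell\le r^{2-\varepsilon}$. The amplitudes of $\mathcal O_X^\bullet$ and of the tangent complex are arbitrary.

**(0.3)** There are two versions for torus actions. For a space $Y$ with an action of a torus $T$, let $J_Y$ be the kernel of $H^\bullet(BT)\to H_T^\bullet(Y)$. For an almost free action on a finite $T$-CW complex, $J_Y$ contains a regular sequence whose length is the rank of $T$.

**Theorem B.** *Let $Y$ be a path-connected $T$-space with finite total Betti number $N$. Suppose that $J_Y$ contains a regular sequence of $r\geq1$ homogeneous elements of degrees $\le L$, and let $1\le\ell\le L$.*

*(a) Suppose that $Y$ is a smooth complex algebraic variety, the action is algebraic, and $\mathrm{gr}^W_wH^i(Y)=0$ whenever $i<w<\ell$. Then*
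$$N>\tfrac12\exp\Big(\tfrac13(r^2\ell/L)^{1/3}\Big).$$

*(b) Suppose instead that $H^i(Y)=0$ for odd $i<\ell$. Then the same inequality holds with $r$ replaced by $\frac12\min(r,\log L)$.*

These results fall short of Halperin's conjecture. The bounds are not exponential, and they deteriorate as $L/\ell$ grows.

We also show that the cohomology they detect cannot be sought in the first few terms of a complex, even when the first differentials are linear. In the Koszul complex these terms have ranks $\binom rj$.

**Theorem C.** *For each $k\ge1$ there is a constant $C_k$ with the following property. For every $r\geq1$ there is a bounded complex $F_0\leftarrow F_1\leftarrow\cdots$ of graded free $\mathbb C[x_1,\dots,x_r]$-modules, with nonzero homology of finite length, whose first $k$ differentials are matrices of linear forms and which satisfies $\operatorname{rk}F_j\le C_k\,r$ for $j\le k$.*

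**(0.4)** The use of a permutation of tensor factors to bound ranks is Walker's idea [W], and the passage from transpositions to cycles is that of the cyclic Adams operations of [BMTW]. Here we keep track of weights and let the length of the cycle grow with $r$. This shows that if the total rank is small, then the equivariant virtual class is exponentially small on a long interval. The two-constants theorem then gives a contradiction. This last step is in the spirit of the work of Borwein, Erdélyi and Kós [BEK] on polynomials with restricted coefficients.

**(0.5)** The paper is organized as follows. In §1 we estimate the character of a free dg-module by means of its cyclic powers. Section 2 contains the analytic argument. Theorems A and B are proved in §3. In §4, which is independent of the rest, we prove Theorem C using abelian varieties.

## 1. Cyclic powers of free dg-modules

**(1.1) Notation.** We work over $\mathbb C$, and cohomology is taken with complex coefficients. A *weighted superspace* is a $\mathbb Z/2$-graded vector space $V=\bigoplus_{w\ge0}V_w$ with finite-dimensional $\mathbb Z/2$-graded components $V_w$. For an even endomorphism $\sigma$ preserving weights, we put
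$$|V|(q)=\sum_w\dim V_w\cdot q^w,\qquad \operatorname{str}_q(\sigma,V)=\sum_w\operatorname{str}(\sigma,V_w)\,q^w.$$

Let $R=\bigoplus_{w\ge0}R_w$ be a finitely generated commutative algebra, purely even, with $R_0=\mathbb C$. For finitely generated weighted $R$-modules the above series converge when $0<q<1$. We always take $q$ in this range.

**(1.1.1) Definition.** *Let $\delta\in\{0,1\}$. A free dg-module of type $\delta$ is a module $F=R\otimes E$, where $E$ is a finite-dimensional weighted superspace, together with an odd $R$-linear map $d$ such that $d^2=0$ and $d(F_w)\subset F_{w+\delta}$. Its rank is $\dim E$, and its character is the polynomial $P_F(q)=\operatorname{str}_q(1,E)$.*

Type 0 occurs for homogeneous dg-schemes. Type 1 occurs in topology, where the weight is the cohomological degree. We say that $f\in R$ *kills* $F$ if $f\cdot\mathrm{id}=dh+hd$ for some odd $R$-linear map $h$.

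**(1.1.2) Lemma.** *Let $G$ be a free dg-module killed by each member of a regular sequence $f_1,\dots,f_r$ of homogeneous elements of positive weights $L_1,\dots,L_r$. Then*
$$|H(G)|(q)\ \le\ \operatorname{rk}(G)\cdot|R|(q)\cdot\prod_{i=1}^r(1-q^{L_i}).$$

**Proof.** Put $G_i=G/(f_1,\dots,f_i)G$. Since $G$ is free as a module, the sequence
$$0\to G_{i-1}\xrightarrow{\,f_i\,}G_{i-1}\to G_i\to0$$
is exact. The homotopy for $f_i$ is $R$-linear, so it descends to $G_{i-1}$. Hence the weight-preserving map $H(G_{i-1})\to H(G_i)$ is injective, and $|H(G)|(q)\le|G_r|(q)$. If $G=R\otimes E$, then
$$|G_r|(q)=|E|(q)\,|R|(q)\prod_i(1-q^{L_i}),$$
and $|E|(q)\le\dim E$. ∎

**(1.2) Traces.** The next lemma is the Lefschetz formula, with an error term when the differential shifts weights.

**(1.2.1) Lemma.** *Let $G$ be a free dg-module of type $\delta$, and let $\sigma$ be an even automorphism of finite order which preserves weights and commutes with $d$. Then*
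$$|\operatorname{str}_q(\sigma,G)|\ \le\ |H(G)|(q)+(1-q^\delta)\,|G|(q).$$

**Proof.** Let $B\subset Z\subset G$ be the boundaries and the cycles. The differential gives an odd $\sigma$-equivariant isomorphism $G_w/Z_w\to B_{w+\delta}$. Therefore
$$\operatorname{str}(\sigma,G_w)=\operatorname{str}(\sigma,H(G)_w)+\operatorname{str}(\sigma,B_w)-\operatorname{str}(\sigma,B_{w+\delta}).$$
Since $B_w=0$ for $w<\delta$, summing over $w$ gives
$$\operatorname{str}_q(\sigma,G)=\operatorname{str}_q(\sigma,H(G))-(1-q^\delta)\sum_w\operatorname{str}(\sigma,B_{w+\delta})\,q^w.$$
The eigenvalues of $\sigma$ are roots of unity, so each supertrace is bounded in absolute value by the corresponding dimension. Finally, $\dim B_{w+\delta}\le\dim G_w$. ∎

**(1.2.2) Lemma.** *Let $E$ be a finite-dimensional weighted superspace, and let $\sigma$ be the cyclic permutation of the factors of $E^{\otimes n}$, acting with the Koszul signs. Then we have an identity of polynomials*
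$$\operatorname{str}_q(\sigma,E^{\otimes n})=\operatorname{str}_{q^n}(1,E).$$

**Proof.** Choose a homogeneous basis of $E$. The operator $\sigma$ permutes the corresponding basis of $E^{\otimes n}$ up to signs, so only the tensors $v^{\otimes n}$ contribute to the trace. Let $v$ have weight $w$ and parity $\epsilon$. Then $v^{\otimes n}$ has weight $nw$, parity $n\epsilon$, and eigenvalue $(-1)^{(n-1)\epsilon}$. Its contribution is $(-1)^\epsilon q^{nw}$. ∎

**(1.2.3) Proposition.** *Let $F$ be a free dg-module of type $\delta$ and rank $N$, killed by a regular sequence of homogeneous elements of positive weights $L_1,\dots,L_r$. Then for all $n\ge1$ and $0<q<1$,*
$$|P_F(q^n)|\ \le\ N^n\Big(\prod_{i=1}^r(1-q^{L_i})+1-q^\delta\Big).$$

**Proof.** Let $G$ be the $n$th tensor power of $F$ over $R$. It is a free dg-module of type $\delta$ and rank $N^n$. Each element killing $F$ also kills $G$, by applying the homotopy to the first factor. The cyclic permutation $\sigma$ commutes with the differential, and Lemma 1.2.2 gives
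$$\operatorname{str}_q(\sigma,G)=|R|(q)\,P_F(q^n).$$
Apply Lemmas 1.2.1 and 1.1.2, use $|G|(q)\le N^n|R|(q)$, and divide by $|R|(q)$. ∎

The point of the proposition is that the left side is evaluated at $q^n$, while the product on the right is evaluated at $q$. At the cost of the factor $N^n$, the interval on which $P_F$ is known to be small becomes $n$ times longer on the logarithmic scale.

## 2. Polynomials with small cyclic traces

**(2.1) Reminder on harmonic measure.** We use the following case of the two-constants theorem; see [R, §4.3].

**(2.1.1) Lemma.** *Let $p$ be an entire function with $|p(s)|\le N$ for $\operatorname{Re}s\ge0$, where $N\ge1$. Suppose that $|p(s)|\le e^{-\rho}$ on the real interval $(0,a]$, where $\rho>0$. Then for real $b>a$,*
$$\log|p(b)|\ \le\ \log N-\frac{2a}{\pi b}\,\rho.$$

**Proof.** The map $u\mapsto\sqrt{u^2+a^2}$ takes the right half-plane conformally onto the right half-plane with $(0,a]$ removed. The function $\log|p(\sqrt{u^2+a^2})|$ is subharmonic and at most $\log N$. Its upper boundary values on the segment $(-ia,ia)$ are at most $-\rho$. The harmonic measure of this segment at the point $\sqrt{b^2-a^2}$ is
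$$\omega=\frac2\pi\arctan\frac a{\sqrt{b^2-a^2}}=\frac2\pi\arcsin\frac ab\ \ge\ \frac{2a}{\pi b}.$$
The maximum principle gives $\log|p(b)|\le(1-\omega)\log N-\omega\rho$. ∎

**(2.2) The main estimate.**

**(2.2.1) Theorem.** *Let $0<\ell\le L$ and $\rho\ge0$. Let $P(q)=\sum_{w\ge0}c_wq^w$ be a real polynomial with $\sum|c_w|\le N$. Assume that:*

*(i) $c_0\ge1$, and $c_w\ge0$ for $w<\ell$;*

*(ii) $|P(q^n)|\le N^ne^{-2\rho}$ for all odd $n\ge1$ and all $q$ with $\exp(-1/(e^2L))\le q<1$.*

*Then $\log(2N)>\frac13(\rho^2\ell/L)^{1/3}$.*

**Proof.** Put $\Lambda=\log(2N)\ge\log2$ and $K=L/\ell\ge1$. Suppose, to the contrary, that
$$\Lambda^3\le\frac{\rho^2}{27K}.\tag{2.2.2}$$
Since $3\Lambda>1$, this implies $\rho>1$, and then $3\Lambda\le\rho^{2/3}\le\rho$.

Let $n$ be the largest odd integer not exceeding $\rho/\Lambda$. Then $n\ge3$, so $\rho/\Lambda<n+2\le5n/3$. Thus
$$n\ge\frac{3\rho}{5\Lambda},\qquad N^n\le e^{n\Lambda}\le e^\rho.$$

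The function $p(s)=P(e^{-s})$ is bounded by $N$ for $\operatorname{Re}s\ge0$. Put
$$a=\frac n{e^2L},\qquad b=\frac\Lambda\ell.$$
Condition (ii) with $q=e^{-s/n}$ gives $|p(s)|\le e^{-\rho}<\frac12$ for $0<s\le a$. Condition (i) gives
$$p(b)\ge1-Ne^{-b\ell}=\tfrac12.$$
In particular $b>a$. Lemma 2.1.1 now shows that
$$\Lambda=\log N+\log2\ \ge\ \frac{2a\rho}{\pi b}=\frac{2n\rho}{\pi e^2K\Lambda}\ \ge\ \frac{6\rho^2}{5\pi e^2K\Lambda^2}.$$
Since $5\pi e^2/6<20$, we get $\Lambda^3>\rho^2/(20K)$. This contradicts (2.2.2). ∎

## 3. Lower bounds for total cohomology

**(3.1) Free dg-modules.** Let $R$ be as in (1.1). It need not be regular.

**(3.1.1) Theorem.** *Let $F=R\otimes E$ be a free dg-module of type $\delta$ and rank $N$, and let $1\le\ell\le L$. Suppose that $E_0\ne0$ and that $E_w$ is purely even for $w<\ell$. Suppose also that $F$ is killed by a regular sequence of $r\ge1$ homogeneous elements of positive weights $\le L$. Put $\rho=r$ if $\delta=0$, and $\rho=\frac12\min(r,\log L)$ if $\delta=1$. Then*
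$$N>\tfrac12\exp\Big(\tfrac13(\rho^2\ell/L)^{1/3}\Big).$$

**Proof.** We apply Theorem 2.2.1 to $P_F$. Condition (i) holds by the assumption on $E$. For $q$ as in (ii), the inequality $1-e^{-x}\le x$ gives
$$\prod_i(1-q^{L_i})\le e^{-2r},\qquad 1-q\le\frac1{e^2L}.\tag{3.1.2}$$
If $\delta=0$, condition (ii) follows at once from Proposition 1.2.3. If $\delta=1$, it follows from the same proposition, because
$$e^{-2r}+\frac1{e^2L}\le(e^{-1}+e^{-2})\,e^{-2\rho}\le e^{-2\rho}.\qquad∎$$

**(3.2) Homogeneous dg-schemes.** Let $S=\mathbb C[x_1,\dots,x_m]$, with the variables of weight 1. In the terminology of [CK, (1.1)], a dg-scheme $X$ with $X^0=\mathbb A^m$ is given by a commutative dg-algebra $A$ in degrees $\le0$ with $A^0=S$. The ideal of $\pi_0(X)$ is $J=d(A^{-1})$.

We call $X$ *homogeneous* if $A$ has a weight grading which extends that of $S$ and is preserved by $d$. We call it *bounded* if $H^\bullet(A)$ is a finitely generated $S$-module. For dg-manifolds this agrees with [CK, Definition 2.2.1].

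For such an $X$, the complex $A$ has a finite minimal graded free resolution $F=S\otimes E$. Here
$$E=H^\bullet(A\otimes^{\mathbf L}_S\mathbb C)$$
is the cohomology of the derived fiber over the origin. The character $P_F$ is the image of the equivariant K-theoretic virtual class of $X$ in $K^{\mathbb G_m}(\mathbb A^m)=\mathbb Z[q,q^{-1}]$.

**Proof of Theorem A.** The complex $A/S$ lies in weights $\ge\ell$, and hence so does $(A/S)\otimes_S^{\mathbf L}\mathbb C$. Therefore $E_0=\mathbb C$, in degree 0, and $E$ has no other components of weight $<\ell$.

Since $J$ is generated in degrees $\le L$, the forms of degree $L$ in $J$ generate an ideal with the same radical as $J$. So $r$ general such forms are a regular sequence.

Let $f=d\xi$ be one of them. Multiplication by $\xi$ is an $S$-linear null-homotopy of multiplication by $f$ on $A$. Thus $f$ acts by zero on $F$ in the derived category of $S$. As $F$ is a bounded complex of free modules, $f$ kills $F$. Now apply Theorem 3.1.1 with $\delta=0$. ∎

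**(3.3) Torus actions.** Let $Y$ be as in Theorem B, with $T$ of rank $m$. Put $S=H^\bullet(BT)$, weighted by cohomological degree, so that $|S|(q)=(1-q^2)^{-m}$.

The Borel fibration has a relative Sullivan model $S\to A$. As a dg-module over $S$, the algebra $A$ is homotopy equivalent to the minimal Hirsch–Brown model
$$F=(S\otimes H^\bullet(Y),d);$$
see [AP]. This is a free dg-module of type 1 and rank $N$, with $H(F)=H_T^\bullet(Y)$. An element of $J_Y$ is a boundary in the algebra $A$. As in (3.2), it therefore kills $F$.

**Proof of Theorem B(b).** Apply Theorem 3.1.1 to $F$, with $\delta=1$. ∎

**(3.4) Smooth varieties.** For algebraic actions the weight filtration removes the error term of Lemma 1.2.1. We use the following facts from [D]. The cohomology of a smooth variety has a functorial mixed Hodge structure, compatible with Künneth isomorphisms and Gysin sequences. The functors $\mathrm{gr}^W_w$ are exact. The weights of $H^i$ are at least $i$.

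**Proof of Theorem B(a).** Put
$$P(q)=\sum_{i,w}(-1)^{i+w}\dim\mathrm{gr}^W_wH^i(Y)\cdot q^w.$$
The absolute values of its coefficients have sum at most $N$. For $w<\ell$ only the term $i=w$ contributes, so condition (i) of Theorem 2.2.1 holds. We verify condition (ii) with $\rho=r$.

Let $n$ be odd. The torus $T=(\mathbb C^*)^m$ acts diagonally on $Y^n$, commuting with the cyclic permutation $\sigma$. Let $T_j\subset T$ be the product of the first $j$ factors. In each degree, $H^\bullet_{T_j}(Y^n)$ is the cohomology of the smooth variety
$$Y_j=\big(Y^n\times(\mathbb C^M\setminus0)^m\big)/T_j,\qquad M\gg0.$$
Its weights in degree $i$ are therefore at least $i$, and we can form the power series
$$\lambda_j(q)=\sum_{i,w}(-1)^{i+w}\operatorname{tr}\big(\sigma,\mathrm{gr}^W_wH^i_{T_j}(Y^n)\big)\,q^w.$$

The map $Y_{j-1}\to Y_j$ is a principal $\mathbb C^*$-bundle. Its Gysin sequence
$$\cdots\to H^{i-2}_{T_j}(Y^n)(-1)\to H^i_{T_j}(Y^n)\to H^i_{T_{j-1}}(Y^n)\to H^{i-1}_{T_j}(Y^n)(-1)\to\cdots$$
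is $\sigma$-equivariant, and gives $\lambda_{j-1}=(1-q^2)\lambda_j$.

Next, apply Lemma 1.2.2 to $E=\mathrm{gr}^WH^\bullet(Y)$, with parity given by the cohomological degree, and substitute $-q$ for $q$. Since $n$ is odd, we obtain $\lambda_0(q)=P(q^n)$. Hence
$$P(q^n)=(1-q^2)^m\lambda_m(q).\tag{3.4.1}$$

Finally, the given regular sequence lies in $J_{Y^n}$, by pullback along a projection $Y^n\to Y$. Let $L_1,\dots,L_r$ be its degrees. Using $w\ge i$, and then Lemma 1.1.2 for the Hirsch–Brown model of $Y^n$, we get
$$|\lambda_m(q)|\le\sum_i\dim H^i_T(Y^n)\,q^i\le N^n(1-q^2)^{-m}\prod_{i=1}^r(1-q^{L_i}).\tag{3.4.2}$$
Together, (3.4.1), (3.4.2) and (3.1.2) give condition (ii). Theorem 2.2.1 finishes the proof. ∎

## 4. Linear complexes with small initial terms

**(4.1) Subvarieties of a very general abelian variety.** Fix $k\ge1$. Let $(\mathcal A,\Theta)$ be a very general polarized abelian variety of dimension $k$ and type $(1,\dots,1,D)$, and let $\theta=c_1(\Theta)$. Put
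$$\mathcal M=\Theta^{\otimes2},\qquad H=H^0(\mathcal A,\mathcal M),\qquad h=\dim H=2^kD.$$

We use three standard facts; see [BL, Chapters 4, 6 and 17].

1. The bundle $\mathcal M$ has no base points.
2. The theta group of $\mathcal M$ acts irreducibly on $H$. It is a central extension of the finite group $K(\mathcal M)$ of translations preserving $\mathcal M$.
3. The rational Hodge classes of degree $2c$ on $\mathcal A$ are the multiples of $\theta^c$ (Mattuck's theorem).

In a symplectic basis of $H^1(\mathcal A,\mathbb Z)$, the coefficients of $\theta^c/c!$ are, up to sign, products of $c$ of the numbers $1,\dots,1,D$. So for $c<k$ this class is integral and primitive. By fact 3, every subvariety of codimension $c<k$ has as its class a positive integer multiple of $\theta^c/c!$.

For an irreducible subvariety $W$, let $\gamma(W)$ be the codimension in $H$ of the space of sections vanishing on $W$. Define constants, independent of $D$, by
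$$m_c=2^cc!+1,\qquad \varepsilon_0=1,\qquad \varepsilon_c=\varepsilon_{c-1}/m_c.$$

**(4.1.1) Lemma.** *If $W$ has codimension $c<k$, then $\gamma(W)\ge\varepsilon_ch$.*

**Proof.** We use induction on $c$, the case $c=0$ being clear. All translates of $W$ under $K(\mathcal M)$ have the same value of $\gamma$.

Suppose first that there are fewer than $m_c$ such translates. The sections vanishing on all of them form a subrepresentation of $H$. It is proper by fact 1, hence zero by fact 2. So $h\le m_c\gamma(W)$, which suffices.

Otherwise, choose $m_c$ distinct translates, and let $U\subset H$ consist of the sections vanishing on all of them. Suppose that $\gamma(W)<\varepsilon_ch$. Then $\operatorname{codim}U<\varepsilon_{c-1}h$. By induction, the base locus of $U$ contains no subvariety of codimension less than $c$.

Hence $c$ general elements of $U$ cut out a subscheme of pure codimension $c$. Its class is
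$$(2\theta)^c=2^cc!\cdot\theta^c/c!,$$
so it has at most $2^cc!$ irreducible components. But the $m_c$ chosen translates are among its components. This is a contradiction. ∎

**(4.1.2) Proposition.** *If $r\le\varepsilon_{k-1}h$, there is an $r$-dimensional subspace $V\subset H^{\oplus k}$ such that every nonzero $s=(s_1,\dots,s_k)\in V$ has a finite zero locus.*

**Proof.** Write $Z_i(s)$ for the zero locus of $s_1,\dots,s_i$, with $Z_0(s)=\mathcal A$. For $0\le i<k$, consider the locally closed subset
$$B_i=\{s\in H^{\oplus k}:\ \dim Z_i(s)\le k-i,\ \ \dim Z_{i+1}(s)\ge k-i\}.$$
It is invariant under nonzero scalars. If $s$ lies in no $B_i$, then $Z_k(s)$ is finite.

If $s\in B_i$, then $s_{i+1}$ vanishes on one of the finitely many components of $Z_i(s)$, and these have codimension $i$. Fixing $s_1,\dots,s_i$ and applying Lemma 4.1.1, we see that $B_i$ has codimension at least $\varepsilon_ih\ge r$. A general $r$-dimensional subspace therefore meets the closure of $\bigcup B_i$ only at the origin. ∎

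**(4.2) Proof of Theorem C.** Given $r$, take the smallest $D$ with $\varepsilon_{k-1}h\ge r$. Then $h\le r/\varepsilon_{k-1}+2^k$. Choose $V$ as in Proposition 4.1.2, and put
$$Q^j=\Lambda^j(\mathbb C^k)\otimes H^0(\mathcal A,\mathcal M^{\otimes(j+1)}),\qquad 0\le j\le k.$$
By Riemann–Roch, $\dim Q^j=\binom kj(j+1)^kh$. This is at most $C_kr$ for a constant $C_k$ depending only on $k$.

Exterior multiplication by $s\in V$ makes $Q^\bullet$ a complex, with differential linear in $s$. It is the complex of global sections of the Koszul complex of $s$, twisted by $\mathcal M$. For $s\ne0$ the section $s$ is regular, so this complex of sheaves is exact in degrees $<k$. Its terms are sums of ample line bundles on an abelian variety, and so have no higher cohomology. Therefore $(Q^\bullet,s)$ is exact in degrees $<k$.

Let $S=\operatorname{Sym}(V^*)\cong\mathbb C[x_1,\dots,x_r]$. Transposing the differentials gives a linear complex
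$$F_0\leftarrow F_1\leftarrow\cdots\leftarrow F_k,\qquad F_j=S(-j)\otimes(Q^j)^*.$$
Its fiber at each point of $V\setminus0$ is exact in degrees $<k$. Hence its homology in these degrees is supported at the origin and has finite length. Moreover $H_0\ne0$, because $F_0\ne0$ and the first differential vanishes at the origin.

Continue the complex by a finite graded free resolution of $\ker(F_k\to F_{k-1})$. The result has no homology in degrees $\ge k$, and so it has all the properties required in Theorem C. ∎
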